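\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate,numberwithinsect]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\NEXP}{\mathbf{NEXP}}
\newcommand{\proofparagraph}[1]{\par\smallskip\noindent\textbf{#1.}\ }

\title{Divisibility in Free Monoids: Decidability of Monadic Simultaneous Rigid \texorpdfstring{\(E\)}{E}-Unification}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Divisibility in Free Monoids}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
We prove that simultaneous rigid \(E\)-unification is decidable when all function symbols have arity at most one.
This question dates from 1996.
It contains two classical decision problems: word equations, and existential Presburger arithmetic with divisibility (EPAD).

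The result follows from a common generalization of the theorems of Makanin and of Bel'tyukov and Lipshitz.
We show that word equations remain decidable together with two further kinds of constraints.
The first is membership in a regular expression that may itself contain variables, as in \(Z\in\{X,Y\}^*\).
The second is membership in the right congruence generated by finitely many pairs of unknown words.
Over one letter, this theory is EPAD\@.

Constraints of the second kind are reachability questions for reversible pushdown automata that push and pop unknown words.
We show that reversibility cannot be dropped.
Reachability for parametric pushdown automata is undecidable, in contrast with the \(\NEXP\)-complete one-counter case, and so is monadic simultaneous rigid reachability.
\end{abstract}

\section{Introduction}

Existential Presburger arithmetic with divisibility (EPAD) is the existential theory of the integers with addition, order, and divisibility.
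It is decidable by the theorem of Bel'tyukov~\cite{Beltyukov} and Lipshitz~\cite{Lipshitz}.
Barros, Cadilhac, and P\'erez~\cite{BCP} recently showed that the \(\NEXP\) upper bound of~\cite{LOW} is tight.

If the number \(m\) is written as the word \(a^m\), then addition becomes concatenation and \(x\mid y\) becomes \(Y\in X^*\).
EPAD is thus a theory of words over one letter.
Over larger alphabets, word equations are decidable by Makanin's theorem~\cite{Makanin}, also with fixed regular constraints~\cite{Schulz}.
The usual way of joining the two theories is to add arithmetic on lengths, and this has just been proved undecidable~\cite{Lengths}.
We join them by lifting divisibility itself to words.

Consider a finite graph \(G\) whose edges \((v,x,w)\) are labeled by words.
A \emph{configuration} is a pair of a vertex and a word, and an edge \((v,x,w)\) allows the steps \((v,xu)\to(w,u)\) for all words \(u\).
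Write \(\leftrightarrow^*\) for the equivalence generated by these steps, and put
\[
 G\models(s,y,t)\iff(s,y)\to^*(t,\eps),
 \qquad
 G\vdash(s,y,t)\iff(s,y)\leftrightarrow^*(t,\eps).
\]
When the edge labels and \(y\) may be unknowns, we call the first statement a \emph{path constraint} and the second a \emph{congruence constraint}.
Path constraints express membership in regular expressions with variables.
Congruence constraints express membership in finitely generated right congruences.
For a single loop labeled by a power of \(a\), both express divisibility.
Our main result is proved in \cref{sec:decidability}.

\begin{restatable}[Main theorem]{theorem}{MainTheorem}\label{thm:main}
Over every finite alphabet, satisfiability is decidable for Boolean combinations of word equations, congruence constraints, and path constraints in which the path constraints occur only positively.
\end{restatable}

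\subparagraph*{Rigid \(E\)-unification.}
A \emph{rigid equation} consists of a finite set \(E\) of equations between first-order terms and a goal \(s=t\).
A ground substitution \(\theta\) solves it if \(s\theta=t\theta\) is a logical consequence of \(E\theta\).
\emph{Simultaneous rigid \(E\)-unification} asks for a common solution of finitely many rigid equations.
It was introduced by Gallier, Raatz, and Snyder~\cite{GRS} for theorem proving with equality, and proved undecidable by Degtyarev and Voronkov~\cite{DV}.

The problem is \emph{monadic} if all function symbols have arity at most one.
Degtyarev, Matiyasevich, and Voronkov~\cite{DMV} decided the case of one unary symbol by a reduction to EPAD, and encoded word equations in the case of several.
Gurevich and Voronkov~\cite{GV} recast the monadic problem as an extension of word equations and solved special cases.
To our knowledge, the general monadic case has been open since.

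\begin{restatable}{corollary}{Rigid}\label{cor:sreu}
Monadic simultaneous rigid \(E\)-unification is decidable.
\end{restatable}

\subparagraph*{Parametric pushdown automata.}
Reachability for parametric one-counter automata is interreducible with EPAD~\cite{HKOW}, and so is \(\NEXP\)-complete~\cite{BCP}.
Replacing the counter by a stack gives \emph{parametric pushdown automata}.
Their transitions push or pop a letter or an unknown word, or test the stack for emptiness.
A path constraint only pops after an initial push, and in a congruence constraint every transition can be undone.
Without such a restriction, decidability is lost.

\begin{restatable}{theorem}{Pushdown}\label{thm:pushdown}
Reachability for parametric pushdown automata over a four-letter stack alphabet is undecidable.
Monadic simultaneous rigid reachability is undecidable as well.
\end{restatable}

\noindent
The latter problem is the directed form of the one in \cref{cor:sreu}, with rewrite rules in place of the equations \(E\).
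Its restriction to rules without variables is \(\mathbf{PSPACE}\)-complete~\cite{CGJV}.

\subparagraph*{Relation to earlier techniques.}
Bounding the exponent of periodicity first is the classical approach to word equations~\cite{Makanin,KP}.
Cutting words at the occurrences of a few distinguished factors is due to Plandowski~\cite{Plandowski}.
Classifying the resulting pieces by their action on an automaton follows Diekert, Guti\'errez, and Hagenah~\cite{DGH}.
In those works the automata are fixed, whereas ours depend on the solution.
The new ingredients are a bound on the number of states needed at the cuts, and a way to carry congruence derivations of unbounded depth across them.
We do not invoke Makanin's theorem.

\section{Background and Technical Overview}\label{sec:overview}

The decision procedure rests on a computable bound on the length of a shortest solution.
All steps toward this bound use one construction, which splits a system into a part about short words and a part about long ones.

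\subsection{Splitting a System}

Congruence constraints are checked by a Euclidean algorithm on words: when one label at a vertex is a prefix of another, subtract it.
For example, two loops labeled by consecutive Fibonacci words reduce to loops labeled \(a\) and \(b\).
The number of subtractions depends on the solution.
However, labels only shrink, so each edge passes from ``large'' to ``small'' at most once.
This divides the algorithm into boundedly many phases, each of which changes only small labels or only large ones (\cref{lem:stratify}).

We then cut the large words at the centers of certain marker factors.
Suppose that a small word can straddle a marker in only boundedly many ways.
Then the pieces between cuts fall into boundedly many classes, according to how they act on the graphs of small words.
We obtain a \emph{low} system on small words and a \emph{high} system whose letters are these classes.
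Both have bounded size, and any two of their solutions combine into a solution of the original system (\cref{lem:split}).

\subsection{Three Choices of Markers}

First, we cut everywhere except inside runs of a letter \(a\).
The low system is then an EPAD formula in the run lengths, so long runs can be shortened.
Second, we cut at the center of every square \(pp\) of an unbordered word \(p\).
Powers of \(p\) become runs of a letter in the high system, which bounds the exponent of periodicity (\cref{prop:exponent}).

Third, we use the ends of the long words as markers, at an arbitrary scale \(\rho\).
The exponent bound limits the ways to straddle a marker, uniformly in \(\rho\).
Two distant scales therefore give the same high system.
Combining the high solution of the coarser scale with the low solution of the finer one shortens any sufficiently long solution (\cref{prop:length}).

\subparagraph*{Discussion.}
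We do not determine the complexity of the problem in \cref{thm:main}.
It is \(\NEXP\)-hard over one letter by~\cite{BCP}, while our upper bound is only computable.
We also leave open the analogue for subgroup membership in free groups.

\section{Preliminaries}\label{sec:preliminaries}

\subparagraph*{Conventions.}
The positions of a word \(w\) are \(0,\ldots,|w|\), and \(w[i,j]\) is the factor between positions \(i\) and \(j\).
The \emph{exponent} of \(w\) is the largest \(m\) such that \(u^m\) is a factor of \(w\) for some nonempty \(u\).
If a word of exponent at most \(E\) has a factor of length \(d+\ell\) with period \(d\ge1\), then
\begin{equation}\label{eq:period}
 \ell<Ed.
\end{equation}
Graphs may have parallel edges and empty labels.
If \(G\vdash(s,y,t)\), we say that \((s,y,t)\) \emph{follows from} \(G\).

\begin{definition}[Systems]
A \emph{system} consists of a finite alphabet \(\Sigma\), finitely many variables, and a conjunction of constraints of the forms
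\[
 X=a\quad(a\in\Sigma),\qquad G\models(s,X,t),\qquad G\vdash(s,X,t),
\]
where the edges of each \(G\) are labeled by variables.
A \emph{solution} \(\sigma\) assigns words to the variables so that all constraints hold.
Its length is \(|\sigma|=\sum_X|\sigma(X)|\).
The \emph{size} of the system counts its letters, variables, vertices, edges, and constraints.
\end{definition}

An equation \(X=Y_1\cdots Y_k\) with \(k\ge0\) is a path constraint on a graph consisting of one path.
We therefore use word equations freely, and we allow letters as labels.
Up to renaming, there are finitely many systems of each size.
A quantity is \emph{bounded} if it is at most a computable function of the size of the system and of any parameters named explicitly.

\begin{lemma}[Basic rules]\label{lem:rules}
\begin{enumerate}
\item \(G\models(s,y,t)\) implies \(G\vdash(s,y,t)\). Adding an edge that follows from \(G\) does not change \(\vdash\).
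\item \emph{Cancellation:} if \(G\vdash(v,x,w)\), then \(G\vdash(v,xy,w')\) if and only if \(G\vdash(w,y,w')\).
\item Subdividing an edge, or adding an edge that ends at a new vertex, changes neither \(\models\) nor \(\vdash\) between old vertices.
\item Both relations are preserved when a morphism is applied to all words.
\end{enumerate}
\end{lemma}
\begin{proof}
Steps are preserved by appending a word and by applying a morphism.
This gives (1), (2), and (4).
In (3), the claim for \(\models\) is clear.
For \(\vdash\), let \((v,x,m)\) be the edge entering the new vertex \(m\).
Replacing each configuration \((m,u)\) by \((v,xu)\) turns every new step into an old step or an equality.
\end{proof}

By (2) and (3), \(G\vdash(s,y,t)\) is equivalent to \(G_0\vdash(s',\eps,t)\), where \(G_0\) is \(G\) with an edge \((s,y,s')\) to a new vertex.
We call this \emph{emptying the goal}.

The arithmetic input to our proof is the following.

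\begin{theorem}\label{thm:external}
\begin{enumerate}
\item EPAD satisfiability is decidable~\cite{Beltyukov,Lipshitz}.
\item Consider an automaton with one counter over \(\mathbb N\), whose transitions add or subtract constants or nonnegative parameters.
For states \(s,t\), one can compute an EPAD formula defining the parameter values for which \((t,0)\) is reachable from \((s,0)\)~\cite{HKOW}, \cite[Section~4.2]{Haase}.
\end{enumerate}
\end{theorem}

\section{Completion and Stratification}\label{sec:stratification}

We recall ground completion in the form we need.
Fix a linear order on the vertices of a graph.
A \emph{slide} takes distinct edges \((v,x,w)\) and \((v,xy,w')\), with \(x\ne\eps\) or \(w<v\), and replaces the second by \((w,y,w')\).
A \emph{turn} deletes an edge \((v,\eps,v)\), or reverses an edge \((v,\eps,w)\) with \(v<w\).
Slides and turns are \emph{moves}.
A graph is \emph{complete} if no move applies.
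Equivalently, its empty edges go downward and the labels leaving each vertex are pairwise prefix-incomparable.

\begin{lemma}[Completion]\label{lem:completion}
Moves preserve \(\vdash\), and every sequence of moves is finite.
In a complete graph, \((s,\eps,t)\) follows exactly when the maximal paths of empty edges from \(s\) and from \(t\) end at the same vertex.
\end{lemma}
\begin{proof}
Preservation follows from \cref{lem:rules}.
Number the vertices by positive integers.
Each move lexicographically decreases the triple formed by the total label length, the sum of all edge endpoints, and the number of upward empty edges.
In a complete graph, \(\to\) is deterministic and terminating.
Two configurations are therefore equivalent exactly when they have the same normal form.
\end{proof}

Fix a set \(\mathcal S\) of words that contains \(\eps\) and is closed under factors.
Words in \(\mathcal S\) are \emph{small}, and the others are \emph{large}.
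Given an assignment \(\tau\), we call a variable or an edge small or large according to its value.

\begin{definition}[Stratified solutions]
A \emph{high pair} consists of graphs \(G,G'\), labeled by variables, with the same vertices and the same small edges, such that \(\tau(G')\) arises from \(\tau(G)\) by slides that turn large edges into large edges.
We index corresponding large edges by \(e\), writing
\[
 (v_e,X_e,w_e)\in G,\qquad (v'_e,Y_e,w_e)\in G'.
\]
Thus \(\tau(Y_e)\) is a suffix of \(\tau(X_e)\).
The constraints of the pair are \(G\vdash(v'_e,Y_e,w_e)\), for all \(e\).

A system \(J\) with solution \(\tau\) is \emph{stratified} if its congruence constraints consist of constraints with only small variables and of the constraints of some high pairs.
\end{definition}

\begin{lemma}[Stratification]\label{lem:stratify}
Let \(\sigma\) solve a system \(I\).
There is a stratified \((J,\tau)\) over the same alphabet, of size bounded independently of \(\sigma\) and \(\mathcal S\), such that:
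\begin{enumerate}
\item \(\tau\) extends \(\sigma\), and each value of \(\tau\) is a factor of a value of \(\sigma\);
\item every solution of \(J\) restricts to a solution of \(I\).
\end{enumerate}
\end{lemma}
\begin{proof}
Keep the letter and path constraints, and replace each congruence constraint as follows.
Empty its goal, obtaining \(G_0\vdash(s',\eps,t)\).
Complete \(\sigma(G_0)\) in rounds of three phases.
\begin{enumerate}[(a)]
\item Apply moves among the small edges as long as possible.
\item Apply slides that turn a large edge into a large edge as long as possible.
\item If the graph is not complete, apply one more move and start a new round.
\end{enumerate}
Phase (b) leaves the small edges unchanged, and a large word is never a prefix of a small one.
The move in (c) is therefore a slide that makes a large edge small.
Small edges stay small, so there is at most one more round than there are edges.

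Record the graph after each phase, giving a new variable to each edge changed in that phase.
Its value under \(\tau\) is the current label.
For (a), require that each small edge of the new graph follow from the small edges of the old graph.
For (b), impose the constraints of the resulting high pair.
For (c), which replaces \((v,Z,w')\) by \((w,Y,w')\) using \((v,X,w)\), impose \(Z=XY\).
Finally, require that \((s',\eps,t)\) follow from the small edges of the last graph.
This holds under \(\tau\) by \cref{lem:completion}.

Under any solution of these constraints, the edges of each recorded graph follow from the preceding graph.
Hence \((s',\eps,t)\) follows from \(G_0\).
\end{proof}

\section{Splitting a System at Markers}\label{sec:splitting}

\subsection{Boundaries and Pieces}

A \emph{marker set} of radius \(\rho\ge1\) is a set \(\mathcal M\) of pairs \((u,v)\) of words of length \(\rho\).
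A position of a word is a \emph{boundary} if, for some \((u,v)\in\mathcal M\), it is immediately preceded by \(u\) and followed by \(v\).
Cutting a word that has a boundary at all its boundaries gives
\[
 h\,c_1\cdots c_m\,t\qquad(m\ge0).
\]
We call \(h\) its \emph{head}, \(t\) its \emph{tail}, the \(c_i\) its \emph{pieces}, and \(c_1\cdots c_m\) its \emph{body}.
Because all markers have the same radius, the following holds.

\begin{description}
\item[(B1)] Let \(y\) have a boundary and occur in \(z\).
From the first to the last boundary of this occurrence, \(y\) and \(z\) have the same boundaries.
If the occurrence is a suffix, then \(y\) and \(z\) also have the same tail.
\end{description}

A position \(0<i<|y|\) of \(y\) is \emph{compatible} with a pair \((u,v)\) if \(y[0,i]\) is suffix-comparable with \(u\) and \(y[i,|y|]\) is prefix-comparable with \(v\).

\begin{description}
\item[(B2)] A boundary of \(z\) that lies strictly inside an occurrence of \(y\) is at a position of \(y\) compatible with some marker.
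\end{description}

Let \((J,\tau)\) be stratified.
We call \(\mathcal M\) \emph{adapted} if the values of \(\tau\) that have a boundary are exactly the large ones.
It has \emph{width} \(\kappa\) if every small value, and every head and tail of a large value, has at most \(\kappa\) positions compatible with some marker.
For the rest of this section, fix an adapted marker set of width \(\kappa\).

\subsection{The Low and High Systems}

\subparagraph*{Low variables.}
The low system \(J^\lo\) is over \(\Sigma\).
It has the small variables of \(J\) and, for each large \(X\), variables \(H_X,T_X\).
Their intended values, denoted by \(\tau^\lo\), are the values under \(\tau\), the heads, and the tails.
Cut each of these words at its compatible positions into at most \(\kappa+1\) \emph{segments}, and introduce a variable for each segment.

For a graph \(G\) labeled by variables of \(J\), define \(K(G)\) as follows.
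Keep the small edges.
Replace each large edge \(e=(v,Y,w)\) by two edges \((v,H_Y,a_e)\) and \((b_e,T_Y,w)\), with new vertices \(a_e,b_e\).
Then subdivide every edge into its segments.
The graphs we use are \(K(G)\) for each path constraint on a graph \(G\), and \(K(G')\) for each high pair \((G,G')\).

\subparagraph*{Classes of pieces.}
Two pieces of large values are in the same \emph{class} if they have the same first letter and label paths between the same pairs of vertices in each of these graphs, under \(\tau^\lo\).
The set \(\Gamma\) of classes has size bounded in terms of \(\kappa\).
For each \(\gamma\in\Gamma\), add a low variable \(C_\gamma\), whose intended value is a shortest piece in \(\gamma\).

For each of our graphs \(K\), let \(\widehat K\) have the same vertices, and an edge \((q,\gamma,q')\) whenever the pieces in \(\gamma\) label a path from \(q\) to \(q'\) in \(K\).
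For each such edge, \(J^\lo\) contains
\begin{equation}\label{eq:piece}
 K\models(q,C_\gamma,q').
\end{equation}

\subparagraph*{High variables.}
The high system \(J^\hi\) is over \(\Gamma\).
It has a variable \(B_X\) for each large \(X\).
The intended value \(\tau^\hi(B_X)\) is the sequence of classes of the pieces of \(\tau(X)\).

\begin{lemma}[Splitting]\label{lem:split}
There are systems \(J^\lo,J^\hi\) on these variables, of size bounded in terms of \(\kappa\), with the following properties.
\begin{enumerate}
\item \(\tau^\lo\) solves \(J^\lo\), and \(\tau^\hi\) solves \(J^\hi\).
\item The variables \(C_\gamma\) occur only in the constraints~\eqref{eq:piece}.
\item Let \(\lambda\) solve \(J^\lo\), let \(\mu\) solve \(J^\hi\), and let \(\varphi\colon\Gamma^*\to\Sigma^*\) send \(\gamma\) to \(\lambda(C_\gamma)\).
Then \(J\) has the solution
\[
 \theta(X)=
 \begin{cases}
  \lambda(X),&X\text{ small},\\
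  \lambda(H_X)\,\varphi(\mu(B_X))\,\lambda(T_X),&X\text{ large}.
 \end{cases}
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put in \(J^\lo\) the equations stating that each small variable, head, and tail is the product of its segments.
We translate the constraints of \(J\) one at a time.
In each case we check \emph{completeness}, which is (1), and \emph{soundness}, which is (3).

\proofparagraph{Constraints on small words}
Letter constraints concern small variables, since a large value has length at least two.
Put them in \(J^\lo\), together with the congruence constraints that have only small variables.
A path with a small label uses only small edges.
So if \(X\) is small, put \(G\models(s,X,t)\) in \(J^\lo\) after deleting the large edges of \(G\).
These translations are sound and complete.

\proofparagraph{Tracing a path}
Let \(\pi\) be a path in \(\tau(G)\) whose label \(z\) is a factor of a large value, and let \(K=K(G)\) be one of our graphs.
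Divide each large edge on \(\pi\) into head, body, and tail.
By (B1), the boundaries of \(z\) along each body are those of that edge.
By (B2), every other boundary of \(z\) lies at a vertex of \(K\) on \(\pi\).
Choose one such vertex for each of them.
At the start and end of the body of \(e\), use \(a_e\) and \(b_e\), respectively.

Every piece of \(z\) outside the bodies now labels a path in \(K\) between the chosen vertices.
It is a piece of a large value by (B1), so its class labels an edge of \(\widehat K\).
Thus the stretches of pieces outside the bodies spell paths in \(\widehat K\).

\proofparagraph{Path constraints}
Consider \(G\models(s,X,t)\) with \(X\) large, and put \(K=K(G)\).
Trace a witnessing path.
Let \(q,q'\) be the vertices at the first and last boundaries of \(\tau(X)\).
Put
\[
 K\models(s,H_X,q),\qquad K\models(q',T_X,t)
\]
in \(J^\lo\), and put
\[
 \widehat K\cup\{(a_e,B_Y,b_e):e=(v,Y,w)\text{ a large edge of }G\}\ \models\ (q,B_X,q')
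\]
in \(J^\hi\).
Tracing proves completeness.
For soundness, apply \(\varphi\) to the high path and replace its edges from \(\widehat K\) by the paths given by~\eqref{eq:piece}.
Adding the two low paths gives a path labeled \(\theta(X)\) from \(s\) to \(t\) in a subdivision of \(\theta(G)\).

\proofparagraph{High pairs: construction}
Let \((G,G')\) be a high pair, and put \(K=K(G')\).
To each edge \(f\) present at some time during the slides, assign a path \(\pi_f\) in \(\tau(G')\) with the same endpoints and label.
An edge of \(\tau(G')\) is its own path.
Going backward, if \(f=(v,xy,w')\) was replaced by \(f''=(w,y,w')\) using \(f'=(v,x,w)\), put \(\pi_f=\pi_{f'}\pi_{f''}\).
If a large edge \(f\) eventually becomes \(e\), then \(\pi_f\) ends with \(e\).

Trace the path of the initial edge \((v_e,\tau(X_e),w_e)\), and let \(q_e\) be the vertex at its first boundary.
For each \(e\), put
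\[
 T_{X_e}=T_{Y_e},\qquad K\models(v_e,H_{X_e},q_e)
\]
in \(J^\lo\).
These hold under \(\tau^\lo\), by (B1) and tracing.
Let \(D\) be \(\widehat K\) together with all the edges \((q_e,B_{X_e},b_e)\).
For each \(e\), put in \(J^\hi\) the constraint
\begin{equation}\label{eq:high}
 D\vdash(a_e,B_{Y_e},b_e).
\end{equation}

\proofparagraph{High pairs: completeness}
Let \(f\) be a large edge, with label \(z\), that eventually becomes \(e\).
Let \(d\) be the first large edge on \(\pi_f\).
Put \(\widehat f=(a_d,\widehat z,b_e)\), where \(\widehat z\) lists the classes of the pieces of \(z\) from the start of the body of that first large edge onward.
We show by induction along the slides that every \(\widehat f\) follows from \(\tau^\hi(D)\).

For an initial edge, the pieces omitted from \(\widehat z\) spell a path in \(\widehat K\) from \(q_e\) to \(a_d\).
Cancel this path from the edge \((q_e,\tau^\hi(B_{X_e}),b_e)\).

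Now let a slide replace \(f\) by \(f''\) using \(f'\), with labels \(xy\), \(y\), and \(x\), respectively.
If \(f'\) is small, then \(\widehat{f''}=\widehat f\) by (B1).
Otherwise \(f'\) eventually becomes some \(e'\), and (B1) gives
\[
 \widehat{f'}=(a_d,\widehat x,b_{e'}),\qquad
 \widehat f=(a_d,\widehat x\,g\,\widehat y,b_e),\qquad
 \widehat{f''}=(a_{d'},\widehat y,b_e).
\]
Here \(d'\) is the first large edge on \(\pi_{f''}\).
The word \(g\) lists the classes of the pieces of \(xy\) between the last body on \(\pi_{f'}\) and the first body on \(\pi_{f''}\).
By tracing, \(g\) spells a path in \(\widehat K\) from \(b_{e'}\) to \(a_{d'}\).
Cancelling first \(\widehat x\) and then \(g\) shows that \(\widehat{f''}\) follows.
For the final edges, the claim is~\eqref{eq:high}.

\proofparagraph{High pairs: soundness}
Let \(G^+\) be \(\lambda(K)\) together with the edges
\[
 \bigl(v_e,\ \lambda(H_{X_e})\,\varphi(\mu(B_{X_e})),\ b_e\bigr).
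\]
Since \(\lambda(T_{X_e})=\lambda(T_{Y_e})\), this graph arises from \(\theta(G)\) by subdividing edges and adding paths that end at the new vertices \(a_e\).
By \cref{lem:rules}(3), the two graphs have the same consequences between old vertices.

The image under \(\varphi\) of each edge of \(\mu(D)\) follows from \(G^+\).
For edges of \(\widehat K\), this is~\eqref{eq:piece}.
For the others, cancel the path \((v_e,\lambda(H_{X_e}),q_e)\).
Hence~\eqref{eq:high} gives \(G^+\vdash(a_e,\varphi(\mu(B_{Y_e})),b_e)\).
Adding the head and tail paths of \(K\) gives \(G^+\vdash(v'_e,\theta(Y_e),w_e)\), so this triple follows from \(\theta(G)\).

\proofparagraph{Size}
The graphs \(K\) and the alphabet \(\Gamma\) have bounded size, and each constraint of \(J\) contributes boundedly many constraints.
\end{proof}

\section{The Exponent of Periodicity}\label{sec:periodicity}

\subsection{Runs of One Letter}

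Fix a letter \(a\).
A \emph{pattern} declares, for each variable, either that it equals a given letter other than \(a\), or that it ranges over \(a^*\).
An assignment following a pattern is a vector of exponents.

\begin{lemma}[Unary systems]\label{lem:unary}
Given a system and a pattern, one can compute \(B\) such that every solution following the pattern is componentwise at least one whose exponents are at most \(B\).
\end{lemma}
\begin{proof}
\proofparagraph{Definability}
We first show that the solutions are effectively definable in EPAD\@.
On configurations in which the word lies in \(a^*\), an edge labeled \(a^m\) subtracts \(m\) from a counter, and its reverse adds \(m\).
By \cref{thm:external}(2), both \(\models\) and \(\vdash\) are therefore definable when all words lie in \(a^*\).
This covers path constraints that read a power of \(a\).
A path reading a letter \(c\ne a\) consists of one \(c\)-edge and of edges with exponent zero, which is also definable.

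For a congruence constraint, empty the goal, obtaining \(G\vdash(s,\eps,t)\).
Let \(G_a\) consist of the edges ranging over \(a^*\).
Derive pairs of vertices by two rules.
\begin{itemize}
\item Derive \((v,w)\) if \((v,\eps,w)\) follows from \(G_a\) with the earlier pairs added as empty edges.
\item Derive \((v',w')\) if \((v,w)\) was derived and \(G\) has edges \((v,c,v')\) and \((w,c,w')\) with \(c\ne a\).
\end{itemize}
There are finitely many repetition-free sequences of pairs, so derivability is definable.
If \((s,t)\) is derivable, then \(G\vdash(s,\eps,t)\).

Conversely, add all derivable pairs to \(G_a\), and let \(Q\) be the set of \(\leftrightarrow^*\)-classes of the configurations \((v,a^i)\) in this graph.
Write \([v]\) for the class of \((v,\eps)\).
The letter \(a\) acts on \(Q\) by appending.
By the two rules, the remaining edges define a partial action \([v]\cdot c=[v']\) of the other letters.
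Extend it arbitrarily to a total action.
Then \([v]\cdot u\) is invariant under all steps of \(G\).
So \(G\vdash(s,\eps,t)\) implies \([s]=[t]\), and \((s,t)\) is derivable.

\proofparagraph{Minimal solutions}
We use the argument of Valk and Jantzen~\cite{VJ}.
Maintain a finite list of solutions, initially empty.
Whether some solution lies above no member of the list is an EPAD question, hence decidable.
If one exists, find it by enumeration and append it.
By Dickson's lemma the process stops.
Let \(B\) bound the entries of the final list.
\end{proof}

\begin{lemma}[Shortening runs]\label{lem:runs}
For each system there is a bounded \(B\) with the following property.
Given a solution \(\sigma\) and a letter \(a\), one obtains another solution by replacing each maximal run \(a^m\) in the values of \(\sigma\) by a suitable run of length at most \(\min(m,B)\).
\end{lemma}
\begin{proof}
Stratify with \(\mathcal S=a^*\cup\Sigma\).
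Take all pairs of letters except \((a,a)\) as markers.
This set is adapted and has width zero.
Heads, tails, and pieces are maximal runs of \(a\) or single other letters.
Thus \(\tau^\lo\) follows a pattern.

Since \(J^\lo\) has bounded size, maximizing over all systems and patterns of that size makes the constant \(B\) of \cref{lem:unary} bounded.
Let \(\lambda\) be the low solution given by that lemma, and combine it with \(\tau^\hi\) by \cref{lem:split}.
Letters other than \(a\) are unchanged, since a class determines its first letter.
A maximal run is a small value, a head, a tail, or a piece.
In the last case it is replaced by \(\lambda(C_\gamma)\), which is no longer than any piece in its class \(\gamma\).
In every case its new length is at most its old length and at most \(B\).
\end{proof}

\subsection{Powers of an Arbitrary Word}

A nonempty word is \emph{unbordered} if no nonempty proper prefix of it is also a suffix.
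Every primitive word has an unbordered conjugate, namely its Lyndon conjugate~\cite[Chapter~5]{Lothaire}.

\begin{proposition}\label{prop:exponent}
The values of a shortest solution of a system have bounded exponent.
\end{proposition}
\begin{proof}
Let \(\sigma\) be a shortest solution, and let \(\sigma(X)\) have exponent \(m\ge4\).
Then \(\sigma(X)\) contains \(p^{m-1}\) for some unbordered \(p\).
Stratify with \(\mathcal S\) the set of words avoiding \(pp\), and use the single marker \((p,p)\).
It is adapted.

If positions \(i<j\) of a word \(z\) are compatible with \((p,p)\) and \(j-i<|p|\), then \(z[i,j]\) is both a prefix and a suffix of \(p\).
So compatible positions are at least \(|p|\) apart.
Small values, heads, and tails avoid \(pp\), so each of their compatible positions is at distance less than \(|p|\) from an end.
The width is therefore at most two, and the size of \(J^\hi\) is bounded independently of \(p\).

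The factor \(p^{m-1}\) gives \(m-3\) consecutive pieces equal to \(p\).
Hence \(\tau^\hi(B_X)\) contains \(\gamma^{m-3}\), where \(\gamma\) is the class of \(p\).
Suppose \(m-3\) exceeds the constant of \cref{lem:runs} for \(J^\hi\).
That lemma gives a high solution obtained by deleting letters, at least one of them from \(B_X\).
Combine it with \(\tau^\lo\).
Each remaining piece is replaced by a shortest piece of its class.
No variable of the original system gets longer, and \(X\) gets shorter, a contradiction.
\end{proof}

\section{Decidability}\label{sec:decidability}

\subsection{Alignments and Short Representatives}

With a bounded exponent, a word can straddle a given cut in few ways.

\begin{lemma}[Few alignments]\label{lem:alignments}
Let \(z\) have exponent at most \(E\), and let \(|u|,|v|\ge\lfloor|z|/2\rfloor\).
At most \(2E\) positions of \(z\) are compatible with \((u,v)\).
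\end{lemma}
\begin{proof}
Put \(h=\lfloor|z|/2\rfloor\).
If \(i<j\le h\) are compatible, then \(z[i,i+h]=v[0,h]=z[j,j+h]\).
So \(z[i,j+h]\) has period \(j-i\), and~\eqref{eq:period} gives \(j-i>h/E\).
There are thus at most \(E\) compatible positions in \([1,h]\).
Symmetrically, there are at most \(E\) in \([|z|-h,|z|-1]\).
\end{proof}

The next lemma bounds a shortest word accepted by several automata with word labels.
The bound is linear in the label length, whereas the product construction gives a power of it.

\begin{lemma}[Short representatives]\label{lem:representatives}
Let a graph have at most \(N\) vertices and \(N\) edges, with labels of length at most \(\ell\ge1\) and exponent at most \(E\).
If some word labels paths between \(r\) given pairs of vertices, then so does a word of length at most \(C\ell\), where \(C\) is computable from \(N,E,r\).
\end{lemma}
\begin{proof}
Take a shortest such word and fix the \(r\) paths.
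At a position of the word, each path is either at a vertex or strictly inside an edge.
In the latter case we call the edge \emph{current}.
The \emph{state} at the position records, for each path, one such vertex or the current edge with its offset.
Distinct positions have distinct states, since otherwise the factor between them could be removed.

Call a position \emph{central} if no edge is current, or if some path is at offset \(\lfloor|z|/2\rfloor\) in a longest current edge, with label \(z\).
In the second case, the offset in every current edge is compatible with the pair formed by the two halves of \(z\).
Given \(z\), \cref{lem:alignments} leaves at most \(2E\) offsets per edge.
So there are at most \(N^r+N\bigl(N(2E+1)\bigr)^r\) central positions.

From a position that is not central, go to offset \(\lfloor|z|/2\rfloor\) in a longest current edge.
The new position is central or has a strictly longer current edge.
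After at most \(N\) such jumps, each of length at most \(\ell\), we reach a central position.
Every position is therefore within \(N\ell\) of a central one, which gives the bound.
\end{proof}

\subsection{Comparing Two Scales}

\begin{proposition}\label{prop:length}
Every satisfiable system has a solution of bounded length.
\end{proposition}
\begin{proof}
Let \(\sigma\) be a shortest solution of \(I\), put \(L=|\sigma|\), and let \(E\) be the bound of \cref{prop:exponent}.

\proofparagraph{The high system at scale \(\rho\)}
For \(\rho\ge1\), stratify with \(\mathcal S\) the set of words shorter than \(2\rho\).
All values of \(\tau\) are factors of values of \(\sigma\).
They have exponent at most \(E\) and length at most \(L\).

As markers, take the prefix and the suffix of length \(2\rho\) of every large value, each divided in the middle.
This set \(\mathcal M\) is adapted and has bounded cardinality.
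Heads and tails have length \(\rho\).
By \cref{lem:alignments}, the width is at most \(2E|\mathcal M|\).
Thus \cref{lem:split} gives a high system \(I_\rho\) whose size is bounded independently of \(\rho\).

There is a bounded integer \(C\ge1\), independent of \(\rho\), such that:
\begin{enumerate}[(a)]
\item \(I_\rho\) has a solution of length at most \(C(L/\rho+1)\);
\item if \(I_\rho\) has a solution of length \(m\), then \(L\le C\rho(m+1)\).
\end{enumerate}
For (a), two occurrences of one marker in a large value are more than \(2\rho/E\) apart, by~\eqref{eq:period}.
So each large value has at most \(|\mathcal M|(EL/\rho+1)\) boundaries, and \(\tau^\hi\) is short enough.

For (b), all values of \(\tau^\lo\), except those of the \(C_\gamma\), are shorter than \(2\rho\).
The variable \(C_\gamma\) only has to satisfy the path constraints~\eqref{eq:piece}.
By \cref{lem:representatives}, applied to the disjoint union of the graphs \(K\), its value can be replaced by one whose length is a bounded multiple of \(\rho\) at most.
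Combining this low solution with the given high solution yields a solution of \(I\) of length at most \(C\rho(m+1)\).
Its length is at least \(L\), by minimality.

\proofparagraph{Two equal high systems}
Let \(N\) bound the number of possible systems \(I_\rho\) up to renaming.
Among the scales \((2C^2)^j\) with \(0\le j\le N\), there are \(\rho<\rho'\) such that \(I_\rho\) and \(I_{\rho'}\) are the same system.
Apply (a) at \(\rho'\) and (b) at \(\rho\).
Since \(\rho'\ge2C^2\rho\),
\[
 L\le C\rho\bigl(C(L/\rho'+1)+1\bigr)\le L/2+2C^2\rho.
\]
Hence \(L\le4C^2(2C^2)^N\).
\end{proof}

\subsection{The Main Theorem and Rigid Equations}

\MainTheorem*
\begin{proof}
A given assignment can be checked against a system, using \cref{lem:completion} for the congruence constraints.
So \cref{prop:length} decides satisfiability of systems.

For a Boolean combination, pass to disjunctive normal form and name all compound words by variables.
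An equation \(X=Y\) is equivalent to \(G\vdash(s,X,t)\), where \(G\) is a single edge \((s,Y,t)\) with \(s\ne t\).
It remains to remove negated congruence constraints.

Empty the goal, obtaining \(G\nvdash(s,\eps,t)\).
By \cref{lem:completion}, this holds exactly when there is a complete graph \(G'\), with the same vertices and no more edges, such that:
\begin{itemize}
\item every edge of \(G\) follows from \(G'\);
\item the maximal empty paths from \(s\) and \(t\) in \(G'\) end at different vertices.
\end{itemize}
Enumerate the possible shapes of \(G'\), including which labels are empty, and use new variables for its labels.
The first condition is a conjunction of congruence constraints, and the second depends only on the shape.
Nonemptiness and prefix-incomparability of labels are finite disjunctions of word equations.
The formula is thus equisatisfiable with a finite disjunction of systems.
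\end{proof}

\Rigid*
\begin{proof}
Let \(\Sigma\) be the set of unary symbols.
Identify the ground term \(f_m(\cdots f_1(c)\cdots)\) with the configuration \((c,f_1\cdots f_m)\).
Enumerate the possible innermost constants of the unknown terms.
Every term then becomes a pair \((c,U)\), where \(U\) is a word over letters and word variables.

For each rigid equation, form a graph on the constants.
For each assumption \((c,U)=(d,V)\), add a new vertex \(z\) and edges \((c,U,z)\) and \((d,V,z)\).
On ground terms, \(\leftrightarrow^*\) is then the least congruence containing the instantiated assumptions, which is the set of their equational consequences.
For the goal \((c,U)=(d,V)\), add an edge \((d,V,t)\) to a new vertex and impose the congruence constraint for \((c,U,t)\).
Now apply \cref{thm:main}.
\end{proof}

\begin{remark}
Negated path constraints make the problem undecidable over one letter.
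For \(y\ge2\), the largest \(m\) with \(a^m\notin\{a^y,a^{y+1}\}^*\) is \(y^2-y-1\), by Sylvester's formula.
It is the only such \(m\) with \(y\mid m+1\) and \(y+1\mid m+y\).
Squaring is therefore definable.
\end{remark}

\section{Undecidability for Parametric Pushdown Automata}\label{sec:pushdown}

We write stacks with the top on the left.
The reachability problem asks whether the parameters can be assigned words so that \((t,\eps)\) is reachable from \((s,\eps)\).
A \emph{test} is such a question for an automaton without emptiness tests.
Finitely many tests with shared parameters can be run in sequence, separated by emptiness tests.
Every path constraint is a test, so word equations and regular constraints are available.

As in the product gadget of~\cite{BCP}, divisibility determines a product once an upper bound is known.
We obtain the bound from a sequence of multiples of \(y\) that must avoid the multiples of \(y+1\).

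\begin{lemma}[Squaring]\label{lem:squaring}
Over the alphabet \(\{a,b,c_0,c_1\}\), a conjunction of tests with auxiliary parameters defines the relation \(Y=a^y\), \(Z=a^{y^2}\), \(y\ge1\).
\end{lemma}
\begin{proof}
A \emph{site} is a word \(c_ia^tb\), and \(t\) is its \emph{value}.
Require \(Y\in a^+\) and \(Z\in a^*\), and write \(Y=a^y\).
Require two auxiliary parameters \(X_0,X_1\) to be products of sites.
Put \(S_i=c_iYb\) and \(W_i=X_iS_i\).
The \emph{height} of a site in a product of sites is its index counted from the right, starting at one.
Impose the following tests.
\begin{enumerate}
\item For each \(i\in\{0,1\}\), the stack \(X_i\) can be emptied by repeating three operations: replace a prefix \(c_iY\) by \(c_{1-i}\); push any letter; pop \(W_{1-i}\).
\item No site of \(X_0X_1\) has a value divisible by \(y+1\).
\item \(Z\) is the run of \(a\)'s in some site of \(W_0W_1\), and \(ZY\in(Ya)^*\).
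\end{enumerate}
To implement (2), push \(X_0X_1\) and process the sites in turn.
Pop \(c_0\) or \(c_1\), and pop \(Ya\) any number of times.
Then pop \(a\), push one or more \(a\)'s, and pop \(Yb\).
This succeeds exactly when the value is \(k(y+1)+r\) with \(k\ge0\) and \(1\le r\le y\).
Condition (3) consists of word equations and path constraints.

\proofparagraph{Soundness}
During test (1), the stack always consists of an arbitrary word on top of some whole sites of \(X_i\).
Each of these sites is unchanged or has been converted once, from \(c_ia^tb\) to \(c_{1-i}a^{t-y}b\).
Indeed, a prefix \(c_iY\) cannot reach into a site from above, and a converted site cannot be converted again.
Moreover, \(W_{1-i}\) ends with \(b\), so popping it removes only whole sites of \(X_i\).

The sites removed by one pop are the last sites of \(W_{1-i}\).
So a site of value \(t\) and height \(h\) in \(X_i\) is matched with a site of \(W_{1-i}\) of value \(t\) or \(t-y\) and height at most \(h\).
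Its own height in \(W_i\) is \(h+1\).
The sites of height one have value \(y\), and (2) excludes the value \((y+1)y\).
By induction on the height, every site of \(W_0\) and \(W_1\) has value \(jy\) with \(1\le j\le y\).
For \(|Z|=jy\), condition (3) says that \(y+1\mid(j+1)y\).
Hence \(j=y\).

\proofparagraph{Completeness}
For a product of sites \(U\), let \(U^+\) result from replacing its first site \(c_ia^tb\) by \(c_{1-i}a^{t+y}b\).
Define
\[
 U_{-1}=S_1,\qquad U_0=S_0,\qquad U_{j+1}=U_j^+U_{j-1}.
\]
For \(j\ge0\), the word \(U_j\) starts with \(c_{j\bmod2}\,a^{(j+1)y}b\), and its values lie in \(\{y,2y,\ldots,(j+1)y\}\).
Let \(W_i\) be the one of \(U_{y-2},U_{y-1}\) whose index has parity \(i\).
Then (2) holds, and so does (3) with \(Z=a^{y^2}\).

The word \(X_i\) is a product of blocks \(U_l^+\), where \(l\) has parity \(1-i\) and \(U_l\) is a suffix of \(W_{1-i}\).
To remove such a block, convert its first site, push the missing prefix of \(W_{1-i}\), and pop \(W_{1-i}\).
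Thus (1) holds.
\end{proof}

\Pushdown*
\begin{proof}
Represent positive integers by words in \(a^+\).
Concatenation gives addition.
\Cref{lem:squaring} gives squaring, and hence multiplication through \((x+y)^2=x^2+2xy+y^2\).
So Hilbert's tenth problem, which is undecidable~\cite{Matiyasevich}, reduces to conjunctions of tests, and these reduce to reachability.

A \emph{rigid reachability constraint} consists of a finite set \(R\) of rewrite rules and two terms \(s,t\).
A ground substitution \(\theta\) solves it if \(s\theta\) rewrites to \(t\theta\) under \(R\theta\).
Identify configurations with monadic ground terms as in \cref{cor:sreu}, and introduce a term variable \(x_v\) for each parameter \(X\) and state \(v\).
Require that \(x_v\) rewrite to \(v\) under the rules \(f(v)\to v\), for all letters \(f\).
For \(v\ne w\), require that \(x_v\) rewrite to \(x_w\) under the rule \(v\to w\).
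These constraints say that \(x_v=(v,X)\) for one word \(X\) and all \(v\).

A transition from \(v\) to \(w\) that pops \(X\) becomes the rule \(x_v\to w\), and one that pushes \(X\) becomes \(v\to x_w\).
Letters are treated in the same way with ground terms.
Each test is now a rigid reachability constraint, so their simultaneous solvability is undecidable.
\end{proof}

\end{document}
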